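\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\rk}{\mathsf{rank}}
\newcommand{\en}{\mathsf{end}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\Sep}{\mathsf{Sep}}
\newcommand{\qw}{q_{\mathsf w}}
\newcommand{\qs}{q_{\mathsf s}}
\newcommand{\dd}{\mathinner{\ldotp\ldotp}}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{problem}[definition]{Problem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{observation}[definition]{Observation}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{fact}[definition]{Fact}
\theoremstyle{definition}
\newtheorem{construction}[definition]{Construction}

\title{Separating Words with $2^{\tilde O(\log^{2/3} n)}$ States}
\author{Claude}
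\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A deterministic finite automaton separates two words if it accepts exactly one of them. The separating words problem, posed by Goral\v{c}\'{\i}k and Koubek (ICALP'86), asks how many states are needed to separate two distinct words of length at most $n$. The established upper bounds are polynomial in $n$. Up to logarithmic factors, they are $n^{2/5}$ by Robson (1989), $n^{1/3}$ by Chase (STOC'21), and $n^{1/4}$ by Bathie (2026).

We prove that $\exp(O((\log n)^{2/3}(\log\log n)^{1/3}))$ states suffice for every pair of words. In particular, the full transformation semigroups have no identities of polynomial length. The automaton finds its way to a position where the words differ by following landmarks. These are selected by a shift-invariant rule that treats periodic and non-periodic fragments separately, as in circular $k$-mismatch sketches.
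\end{abstract}

\section{Introduction}
Telling two given inputs apart is among the simplest tasks that can be asked of a machine. A deterministic finite automaton (DFA) \emph{separates} words $X$ and $Y$ if it accepts exactly one of them. Equivalently, it reaches different states on $X$ and on $Y$.

\begin{problem}[Separating words~\cite{GK86}]
Let $\Sep(n)$ be the smallest number such that every two distinct words of length at most $n$ are separated by a DFA with at most $\Sep(n)$ states. How fast does $\Sep(n)$ grow?
\end{problem}

Goral\v{c}\'{\i}k and Koubek~\cite{GK86} proved that $\Sep(n)$ is $\Omega(\log n)$ and $o(n)$. Robson~\cite{R89} obtained the bound $O(n^{2/5}\log^{3/5}n)$, which stood until Chase~\cite{C21} proved $O(n^{1/3}\log^7 n)$. Xu~\cite{X26} and Kazana~\cite{K26} reduced the logarithmic factor, and Bathie~\cite{B26} recently reached $O(n^{1/4}\log^8 n)$.\footnote{A 2025 preprint (arXiv:2503.23184) claims $O(\log^2 n)$. The later papers cited here treat the problem as open, and so do we.} These results leave open whether a polynomial number of states is necessary.

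\subparagraph*{Selecting positions.}
A small automaton cannot count up to the position where $X$ and $Y$ differ, so it has to recognize where it is from the letters it reads. A similar difficulty arises in sketching a string that is known only up to rotation. There, Golan, Kociumaka, Kopelowitz, Porat, and Uzna\'nski~\cite{GKKPU20} obtain reference points from a selection rule that commutes with shifts. In non-periodic fragments the rule selects by content, because occurrences of such fragments are far apart. In periodic fragments it selects positions that break the period. We make a similar distinction at many scales at once, with reference points that an automaton can recognize.

\subparagraph*{Our results.}
We show that $\Sep(n)$ is subpolynomial. The theorem holds over any alphabet and makes no assumption about repetitions in the words.

\begin{theorem}\label{thm:main}
$\Sep(n)\le \exp\big(O((\log n)^{2/3}(\log\log n)^{1/3})\big)$.
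\end{theorem}

Two words form an identity of the semigroup $T_k$ of all self-maps of a $k$-element set if and only if no $k$-state DFA separates them. Bulatov et al.~\cite{BKSS17} asked whether $T_k$ has short identities.

\begin{corollary}\label{cor:id}
Every non-trivial identity of $T_k$ has length $\exp\big(\Omega((\log k)^{3/2}/(\log\log k)^{1/2})\big)$.
\end{corollary}

We do not determine the exact order of growth of $\Sep(n)$.

\subparagraph*{Related work.}
Robson~\cite{R89} and Chase~\cite{C21} combine a position counter modulo a prime with the occurrences of one non-periodic word. Bathie~\cite{B26} treats these occurrences as a stream of reports and looks for a short timed pattern in that stream. His two-level construction is the closest predecessor of ours, in which the number of levels grows with $n$. Identifying a word by few letters goes back to Vishkin's deterministic sampling~\cite{V91}, and we use it in the form of the partial identifiers of Wigderson and Yehudayoff~\cite{WY12}. Filtering candidates through windows of geometrically growing length is familiar from streaming pattern matching~\cite{PP09}, and locally consistent selection also underlies string synchronizing sets~\cite{KK19}. Variants and special cases of the problem are surveyed in~\cite{DESW11}.

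\section{Algorithmic Overview and Organization}
The automaton has one \emph{clock}, which counts positions modulo a prime $p$, and $O(J)$ \emph{layers} with one small register each. A layer reads a stream of signals, called \emph{fires}, from the layer below and produces a sparser stream. Every two layers extend by a factor $K\approx n^{1/J}$ the distance over which the automaton can keep its bearings. All layers share the clock, so we pay for $p$ only once. A register has $(\log n)^{O(J)}$ values, and the total number of states is $K^{O(1)}(\log n)^{O(J^2)}$.

\subparagraph*{Selection scheme.}
A \emph{site} is a position identified by a few letters from nested windows, and a \emph{zone} is typically a short interval with many sites. Sites and zones have ranks, which depend only on content. The main property is that the letters of a site can match often in an interval only if that interval contains a zone of smaller rank. A layer can therefore reach a given position through few zones, so that few false matches lie between consecutive ones. For a suitable $p$, none of these agrees with the clock.

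\subparagraph*{Errors.}
A register checks the distance between two fires only modulo a small prime. We use many sites and independent primes, so that even a false fire implies an actual match. A false fire can also leave a register waiting for a signal that never comes. However, the match behind it shows that a zone of at most the same rank is present. We use such zones as \emph{guards}, which release the register.

\subparagraph*{Periodic fragments.}
No small automaton can single out a position deep inside a long periodic fragment. To check a letter there, a layer verifies that a certain fire recurs regularly. A periodic fragment serves as a landmark through the letter that breaks its period. To keep that landmark silent when the period continues, we also plan the behavior of the automaton on the periodic continuation.

\subparagraph*{Organization.}
Section~\ref{sec:sel} constructs the selection scheme. Section~\ref{sec:aut} describes the automaton, Section~\ref{sec:cor} proves it correct, and Section~\ref{sec:main} derives the main results.

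\section{Preliminaries}
Words of different lengths are separated by counting modulo a prime of size $O(\log n)$. Moreover, a DFA that reaches different states on $X\$$ and $Y\$$ does so on $X$ and $Y$. Hence, we fix distinct words $X,Y$ of the same, sufficiently large length $n$, and we assume that the last letter of $X$ occurs nowhere else in $X$.

\emph{Time} $t$ is the moment just after position $t$ is read. The interval $(a,b]$ consists of the positions $a+1,\ldots,b$, its \emph{endpoints} are the times $a$ and $b$, and $T(a,b]$ is the corresponding fragment of a word $T$. Logarithms are binary.

\subparagraph*{Parameters.}
Let $\lambda=\lceil\log n\rceil$, $J=\lceil(\lambda/\log\lambda)^{1/3}\rceil$, and $K=2^{\lceil\lambda/J\rceil}$, so that $K^J\ge n$. The following parameters are $\lambda^{O(1)}$:
\[m=10\lambda,\quad \qw=2m^2,\quad z=(\qw+1)(J+2),\quad q^*=(2\qw+5)z,\quad \qs=m^2(q^*+1).\]
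The following ones are $K^{O(1)}\lambda^{O(J^2)}=n^{o(1)}$:
\begin{gather*}
F=\lambda^{2J},\qquad N=F^{2J+2},\qquad B_0=8K^2(\qs+1)(J+2),\qquad B=(J+2)B_0,\\
E=5K^2,\qquad G=100N^2B,\qquad D=4\qs G,\qquad M=GD.
\end{gather*}
Finally, $L_j=DK^j$.

\subparagraph*{Periods.}
A \emph{run} with period $\pi$ is a finite fragment of length at least $2\pi$ whose shortest period is $\pi$ and which cannot be extended with this period in either direction. Its \emph{scale} is the smallest $k\ge1$ with $\pi\le K^k$; thus $K^k\le K\pi$. For a run $V$, we write $V^\infty$ for its two-sided infinite periodic extension, in the same coordinates.

\begin{fact}[Fine and Wilf~\cite{FW65}]\label{fct:fw}
A word of length at least $\pi+\pi'$ with periods $\pi$ and $\pi'$ has period $\gcd(\pi,\pi')$. Consequently, distinct runs with periods $\pi,\pi'$ share fewer than $\pi+\pi'$ positions. Moreover, if $V$ has period $\pi$, then every run of $V^\infty$ has period below $\pi$ and length below $2\pi$.
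\end{fact}

A \emph{text} is either $X$ or a word $V^\infty$, where $V$ is a run of a text and spans at least $4K+1$ periods. By induction, if $V$ has scale $k$, then all factors of $V^\infty$ of length at most $2K^k$ occur in $X$.

\subparagraph*{Partial identifiers.}
The next lemma is a version of a result of~\cite{WY12}. We include the short proof.

\begin{lemma}\label{lem:pid}
Every factor $W$ of $X$ can be assigned a set $P(W)\subseteq[1\dd|W|]$ of size at most $2\lambda$ and a \emph{digit} $d(W)\in[0\dd\lambda]$ with the following property. If a factor $W'\ne W$ of the same length agrees with $W$ on $P(W)$, then $d(W')<d(W)$.
\end{lemma}
\begin{proof}
Let $c(W,P)$ be the number of distinct factors of length $|W|$ that agree with $W$ on $P$. Let $\kappa(W)=\min_P c(W,P)(3/2)^{|P|}$, let $P(W)$ attain the minimum, and set $d(W)=\lfloor\log\kappa(W)\rfloor$. The size bounds follow from $1\le\kappa(W)\le n$. Suppose that $W'$ agrees with $W$ on $P=P(W)$ and differs at $i$. By minimality, $c(W,P\cup\{i\})\ge\frac23c(W,P)$. Hence $c(W',P\cup\{i\})\le\frac13c(W,P)$, and so $\kappa(W')\le\frac12\kappa(W)$.
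\end{proof}

\section{Construction of the Selection Scheme}\label{sec:sel}
\subsection{Sites and Their Ranks}
Let $T$ be a text and $k\in[1\dd J]$. The \emph{$k$-window} at time $t$ is $W_k(t)=T(t,t+2K^k]$. The time $t$ is \emph{$k$-closed} if $W_k(t+\delta)\ne W_k(t)$ for all $\delta\in[1\dd K^k]$. Thus, $k$-closed times with equal $k$-windows are more than $K^k$ apart.

\begin{definition}
A \emph{site} of scale $k$ is a pair $(t,k)$ such that its \emph{extent} $(t,t+4K^k]$ lies in $T$ and $t$ is $h$-closed for all $h<k$. The site is \emph{closed} if $t$ is also $k$-closed, and \emph{open} otherwise. Its \emph{rank} is the sequence $(d(W_1(t)),\ldots,d(W_k(t)),c)$, where $c=\lambda+1$ for a closed site and $c=\lambda+2$ for an open site.
\end{definition}

If $V$ has scale $k$, then no time of $V^\infty$ is $k$-closed. Hence the windows of every site occur in $X$, and the digits are defined. Ranks are ordered lexicographically, and we add a largest rank $\top$. There are at most $F_0=(\lambda+3)^{J+1}$ ranks. For the rank $\rho$ of a site, $\rho^-$ denotes $\rho$ with the last entry set to $\lambda+1$. If the site is open, then $\rho^-$ is the immediate predecessor of $\rho$.

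The following is immediate from Fact~\ref{fct:fw}.

\begin{observation}\label{obs:slide}
Suppose that the $k$-window of a site $(t,k)$ has shortest period $\pi\le K^k$, as is the case for every open site. Then every run with period $\pi$ containing this window has scale $k$. The occurrences of the window in such a run form an arithmetic progression with difference $\pi$. All of them are $h$-closed for $h<k$, and exactly the last one is $k$-closed. That an occurrence is the last one is witnessed by a single letter among the $\pi$ letters following the window.
\end{observation}

The \emph{probes} of a site $S=(t,k)$ are the positions $t+P(W_h(t))$ for $h\le k$, together with the witness of Observation~\ref{obs:slide} for every $h\le k$ such that $t$ is $h$-closed and $W_h(t)$ has a period at most $K^h$. The site \emph{matches} a text $T'$ at time $t'$ if, after a shift by $t'-t$, its extent lies in $T'$ and the letters at all its probes agree with $T'$. The match is \emph{exact} if the $k$-windows are equal. A site or a match lies \emph{in} an interval if its extent does.

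\begin{lemma}\label{lem:match}
Suppose that $S=(t,k)$ matches at $t'$.
\begin{enumerate}
\item If the match is exact, then $(t',k)$ is a site of rank $\rk(S)$ or $\rk(S)^-$.
\item Otherwise, let $h$ be the smallest scale at which the windows differ. Then $(t',h)$ is a site of rank below $\rk(S)^-$.
\end{enumerate}
Exact matches are at least $K^{k-1}$ apart, and inexact matches with the same $h$ are at least $K^{h-1}$ apart.
\end{lemma}
\begin{proof}
At every scale where the windows are equal and $t$ is closed, $t'$ is closed too: either the window has no short period, or the witness is probed. This gives the first claim and the bounds on distances, and it shows that $(t',h)$ is a site. By Lemma~\ref{lem:pid}, its $h$th digit is smaller than that of $S$.
\end{proof}

\subsection{Periodic Fragments}
Let $V$ be a run with period $\pi$ and scale $k$ that spans at least $4K+1$ periods. We define $\rho(V)$ as the smallest rank of a site of $V^\infty$. It is attained by an open site of scale $k$. Indeed, by Observation~\ref{obs:slide}, a site of scale $h<k$ can be moved to a closed site with the same digits, and the latter gives a site of scale $h+1$ and smaller rank. An extent of scale $k$ has length at most $4K\pi$, which yields the following.

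\begin{observation}\label{obs:overlap}
Every site in $V$ has rank at least $\rho(V)$. If a run $V'$ with period $\pi'$ shares at least $(4K+1)\pi'$ positions with $V$, then $\rho(V)\le\rho(V')$.
\end{observation}

A run $(a,b]$ with period $\pi$ is \emph{long} if $b-a\ge D\pi$. The times in $[a+E\pi\dd b]$ are then \emph{deep} in this run. For $j\in[0\dd J]$, a \emph{$j$-cut} is a time that is not deep in any long run of scale at most $j$. A \emph{$j$-cell} is an interval between consecutive $j$-cuts. Every time is a $0$-cut, and $0$ and $n$ are $J$-cuts of $X$. In a text $V^\infty$, we use these notions only for $j$ smaller than the scale of $V$.

\begin{lemma}\label{lem:cuts}
Let $V=(a,b]$ be a run with period $\pi$ and scale $k$. Among any $\pi$ consecutive times in $[a+2\pi\dd b]$, one is not deep in any run with period below $\pi$; in particular, it is a $(k-1)$-cut. The same holds for any $\pi$ consecutive times of $V^\infty$.
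\end{lemma}
\begin{proof}
Call a time \emph{$\pi$-clean} if no $E$th power of a word shorter than $\pi$ ends there. We prove by induction on $\pi$ that one of the given times is $\pi$-clean. By Fact~\ref{fct:fw}, such a power ending in $[a+2\pi\dd b]$ is shorter than $2\pi$. It therefore suffices to find one $\pi$-clean time in $V^\infty$.

If no run of $V^\infty$ spans $E$ periods, then every time is $\pi$-clean. Otherwise, let $(a',b']$ be such a run with the largest period $\pi'$. By induction, some $t\in[a'+2\pi'\dd a'+3\pi']$ is $\pi'$-clean. If $t$ were not $\pi$-clean, then an $E$th power with shortest period exactly $\pi'$ would end at $t$. It would share $2\pi'$ positions with $(a',b']$ and hence lie in $(a',t]$, which is too short.
\end{proof}

\begin{lemma}\label{lem:cell}
Let $C=(c,c']$ be a $j$-cell of length greater than $1$. Let $k\le j$ be the largest scale of a run with a deep time strictly between $c$ and $c'$. There is exactly one such run $V=(a,b]$ of scale $k$, called the \emph{main run} of $C$. If $\pi$ is its period, then:
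\begin{enumerate}
\item\label{it:shape} $a+(E-1)\pi\le c<a+E\pi$, and $c'$ is the first $(k-1)$-cut after $b$;
\item\label{it:deep} if a time inside $C$ is deep in a run $V'$ of scale at most $j$, then $\rho(V)\le\rho(V')$;
\item\label{it:sites} if $C$ contains $k+1$ sites of rank at most $\rho$ with disjoint extents, then $\rho(V)\le\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V$ be any such run. All its deep times lie inside $C$. Periods of the same scale differ by a factor of at most $K$. So, by Fact~\ref{fct:fw}, no time lies in two distinct runs of scale $k$ and at least $E-1$ periods from the beginning of each. Hence, Lemma~\ref{lem:cuts} gives a $k$-cut among the $\pi$ times preceding $a+E\pi$. There is no $k$-cut inside $C$, so $c$ is among these times. The same remark, applied to $c$, shows that $V$ is unique. It follows that no time strictly between $b$ and $c'$ is a $(k-1)$-cut, which completes~\eqref{it:shape}.

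We prove the other claims by induction on $k$. Let $C'=(c'',c']$ be the $(k-1)$-cell containing position $b+1$. By Lemma~\ref{lem:cuts}, $b-\pi<c''\le b$. If $C'$ has a main run $V''$, then $E-1$ periods of $V''$ end at $c''$ and lie in $V$, so $\rho(V)\le\rho(V'')$ by Observation~\ref{obs:overlap}. In~\eqref{it:deep}, if the time is at most $b$, then Observation~\ref{obs:overlap} applies to $V'$ in the same way. Otherwise, the time lies inside $C'$ and we use induction. In~\eqref{it:sites}, either some site lies in $V$, or at least $k$ of them lie in $C'$ and we use induction.
\end{proof}

\subsection{Zones}
A \emph{certificate} is a sequence of sites with disjoint extents, called its \emph{parts}. It is \emph{weak} if it has $\qw$ parts and \emph{strong} if it has $\qs$ parts. A \emph{periodic certificate} of a run $V$ with period $\pi$ and scale $k$ consists of sites of rank $\rho(V)$ in $V$, spaced $G\pi$ apart. Every subinterval of $V$ of length $qG\pi$ contains a periodic certificate with $q$ parts. By Lemma~\ref{lem:cuts}, we can and always do place it so that every extent is followed, within the subinterval and before the next extent, by a $(k-1)$-cut.

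\begin{definition}
A \emph{$j$-zone} is an interval whose endpoints are $j$-cuts and which is of one of the following kinds.
\begin{itemize}
\item A \emph{letter}: a $j$-cell of length $1$. Its rank is $\top$.
\item A \emph{run cell}: a longer $j$-cell. Its rank is $\rho(V)^-$, where $V$ is the main run.
\item A \emph{plain zone}: an interval of length at most $L_j$ together with a weak or strong certificate in it, whose parts have scale at most $j$ and are separated by $j$-cuts. Its rank is the largest rank of a part.
\item A \emph{tail} of a run $V=(a,b]$ with period $\pi$ and scale $k\le j$ that is not long: an interval $(e,e']$, where $a\le e\le b-\qw G\pi$ and $e'$ is the first $(k-1)$-cut after $b$. It comes with a weak periodic certificate in $(e,b]$, and its rank is $\rho(V)^-$.
\end{itemize}
Run cells and plain zones with strong certificates are called \emph{strong}.
\end{definition}

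In the next three lemmas, $I$ is an interval whose endpoints are $j$-cuts.

\begin{lemma}\label{lem:extract}
Let $q\in\{\qw,\qs\}$. Suppose that a subinterval of $I$ of length at most $L_j$ contains $(q+1)(J+2)$ sites of scale at most $j$ and rank at most $\rho$, with disjoint extents. Then $I$ contains a $j$-zone of rank at most $\rho$ that is a run cell or a plain zone with $q$ parts.
\end{lemma}
\begin{proof}
If $J+1$ consecutive sites lie in one $j$-cell, apply Lemma~\ref{lem:cell}\eqref{it:sites}. Otherwise, every $J+1$ consecutive sites span a $j$-cut, and taking every $(J+2)$th site yields a plain zone.
\end{proof}

The first main property of the scheme says that false matches are rare in the absence of zones of smaller rank. Let $S$ be an open site whose window has shortest period $\pi$. A match of $S$ at $t'$ is \emph{lasting} if it is exact and the period $\pi$ continues until time $t'+2M\pi$.

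\begin{lemma}\label{lem:few}
Suppose that $|I|\le L_{j+1}$ and that $I$ contains no strong $j$-zone of rank below $\theta$. Let $S$ be a site of scale $k\le j$, taken from any text.
\begin{enumerate}
\item\label{it:a} If $\rk(S)\le\theta$, then $S$ has at most $DB$ matches in $I$.
\item\label{it:b} If $S$ is open with period $\pi$ and $\rk(S)^-\le\theta$, then its non-lasting matches in $I$ are covered by $DB$ points and $B$ arithmetic progressions. Each progression has difference $\pi$ and at most $2M$ terms, and lies in one run with period $\pi$.
\item\label{it:c} If $\theta=\top$, then $|I|\le DB$ (also for $j=0$).
\end{enumerate}
\end{lemma}
\begin{proof}
For $h\le j$, the interval $I$ cannot contain more than $B_0$ sites of scale $h$ and rank below $\theta$ that are pairwise at least $K^{h-1}$ apart. Otherwise, one of $2K$ intervals of length $L_j/2$ would contain the times of more than $4K(\qs+1)(J+2)$ of them. Taking every $4K$th one makes the extents disjoint, and Lemma~\ref{lem:extract} gives a strong zone of rank below $\theta$.

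This proves~\eqref{it:c}: for $j\ge1$, all but the last $4K$ times of $I$ give sites of scale $1$ in $I$, and for $j=0$ we have $|I|\le DK$.

Now suppose that $\rk(S)^-\le\theta$. By Lemma~\ref{lem:match}, there are at most $JB_0$ inexact matches. If $k=j$, there are at most $L_{j+1}/K^{j-1}=DK^2$ exact matches, and both \eqref{it:a} and \eqref{it:b} follow.

Let $k<j$. All but at most $4K$ of the $k$-closed exact matches give sites of scale $k+1$ in $I$, and their ranks are below $\rk(S)^-$. So there are at most $B_0+4K$ such matches, which settles the case of closed $S$. If $S$ is open, group the exact matches by the runs of Observation~\ref{obs:slide}. Every group but the last ends with a $k$-closed match, so there are at most $B_0+4K+1$ groups. The non-lasting matches of a group are among the last $2M$ occurrences in its run, which proves~\eqref{it:b}.

Finally, let $S$ be open with $\rk(S)\le\theta$. If a match were deep in its run $V'$, then, by Lemma~\ref{lem:cell}\eqref{it:deep}, the surrounding $j$-cell would be a strong zone in $I$ of rank below $\rho(V')\le\rk(S)$. Hence every group has at most $D$ elements, which proves~\eqref{it:a}.
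\end{proof}

The second main property says that a sufficiently long match always comes with a zone.

\begin{lemma}\label{lem:guard}
Suppose that $q^*$ consecutive parts of a certificate match in $I$ with a common shift.
\begin{enumerate}
\item If the certificate belongs to a plain $j$-zone of rank $\rho$, then $I$ contains a $j$-zone of rank at most~$\rho$.
\item Suppose that it is a periodic certificate of a run $V$ with period $\pi$ and scale $k\le j$, and that no exact match among these is less than $D\pi$ from the right endpoint of $I$. Then $I$ contains a $j$-zone of rank at most $\rho(V)^-$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases the matches span at most $L_j$ positions. The first claim follows from Lemmas~\ref{lem:match} and~\ref{lem:extract}, and so does the second if at least $z$ matches are inexact. Otherwise, group the at least $2z(\qw+2)$ exact matches by runs.

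Suppose that there are at least $2z$ groups. The last occurrence of the window in each run precedes the matches of the next group. Taking it in the first, third, \dots, $(2z-1)$th run gives $z$ closed sites of rank $\rho(V)^-$. Their extents are disjoint because matches are at least $G\pi$ apart, so Lemma~\ref{lem:extract} applies.

Otherwise, some run $V'=(a,b]$ has $\qw+3$ matches $t_1<t_2<\cdots$, and $\rho(V')=\rho(V)$. If $V'$ is long, then $t_2$ is deep in it, and the $j$-cell around $t_2$ is the required zone by Lemma~\ref{lem:cell}\eqref{it:deep}. If not, then $b<t_1+D\pi$, so $b$ precedes the right endpoint of $I$. Let $e$ be a $(k-1)$-cut with $t_2\le e<t_2+\pi$, and let $e'$ be the first $(k-1)$-cut after $b$. Then $(e,e']\subseteq I$. If $e$ and $e'$ are $j$-cuts, this interval is a tail of rank $\rho(V)^-$.

In the remaining case, $e$ or $e'$ is deep in a run $V''$ whose scale is in $[k\dd j]$, so its period satisfies $\pi''\ge\pi/K$. If this time is $e'$, then Lemma~\ref{lem:cuts} applied to $V''$ gives $e'-b\le\pi''$. In either case, $V''$ shares at least $\min((E-1)\pi'',G\pi)\ge(4K+1)\pi$ positions with $V'$. Hence $\rho(V'')\le\rho(V)$, and the $j$-cell around the deep time is the required zone.
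\end{proof}

\section{The Automaton}\label{sec:aut}
\subsection{The Plan}
We first choose, from the top layer down, what the automaton should recognize. The plan consists of \emph{scenarios}. A scenario has a text, a start time, and layers numbered from $0$ to its top layer. Each layer holds pairwise disjoint intervals called \emph{tasks}. The endpoints of a task in layer $\ell$ are $\lfloor\ell/2\rfloor$-cuts, and the tasks of layer $2j$ are $j$-zones. In particular, the tasks of layer $0$ are letters. A task $Z$ has a rank, a right endpoint $\en(Z)$, and a set of positions called its \emph{payload}.

The main scenario has text $X$, start time $0$, and top layer $2J+1$. The only task in that layer is the \emph{root} $(0,n]$. Its rank is $\top$, and its payload is one position $i^*$ with $X[i^*]\ne Y[i^*]$.

\begin{construction}\label{con:plan}
The tasks of layer $\ell\ge1$ generate those of layer $\ell-1$ as follows.
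\begin{enumerate}
\item \emph{Even layers, $\ell=2j$.} Let $Z=(c,c']$ be a run cell whose main run $V=(a,b]$ has scale $j$ and period $\pi$, and let $H=\qs G\pi$. Using Lemma~\ref{lem:cuts}, choose $(j-1)$-cuts $c=c_0<\cdots<c_h$, with $h\ge1$, so that all $c_{i+1}-c_i$ and $b-c_h$ lie in $[H\dd3H]$. Create the \emph{entry task} $(c_0,c_1]$, the \emph{exit task} $(c_h,c']$, and an \emph{inner task} for every other $(c_i,c_{i+1}]$ that meets the payload. Each of them receives a strong periodic certificate of $V$. The exit task has rank $\rho(V)^-$, and the others have rank $\rho(V)$. The \emph{children} of $Z$ are the entry task and the exit task.

Every other zone has one child, which is a copy of itself. The copy of a plain zone is a \emph{plain task}, and the copy of a tail of a run of scale $j$ is an \emph{exit task}. Plain, entry, inner, and exit tasks are called \emph{certified}.

\item \emph{Odd layers, $\ell=2j+1$.} A task that is neither certified nor the root is also a $j$-zone, and this zone is its only child.

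Let $Z$ be certified or the root. Add to its payload the probes of its parts and, for an exit task of a run $(a,b]$, the position $b+1$. As children, take the $j$-cells that contain a payload position, the first or last position of $Z$, or the last position of the extent of a part. A cell of the last sort is the \emph{closer} of that part.

Then insert strong $j$-zones as further children until no interval between consecutive children $u,v$ contains a strong $j$-zone of rank below $\max(\rk(u),\rk(v))$. Among the offending zones, insert one that ends first if $\rk(u)\ge\rk(v)$, and one that starts last otherwise.

\item \emph{Guards.} An \emph{outer gap} is the interval between a task of layer $\ell$ and the previous task of that layer or, if there is none, the whole text to its left. In every outer gap, consider the $\lfloor\ell/2\rfloor$-zones other than letters. Choose one of smallest rank that ends last, and repeat in the part of the gap to its right as long as possible. For odd $\ell$, the chosen zones become tasks of layer $\ell-1$. For even $\ell$, only their last children, as defined in step~1, do. These tasks are the \emph{guards}.

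\item \emph{Continuations.} Every exit task $Z$ of layer $\ell=2k-1$, with run $V$, creates a scenario $\sigma_Z$. Its text is $V^\infty$, its start time is the end of the first child of $Z$, and its top layer is $2k-2$. The only task in that layer is a $(k-1)$-zone of $V^\infty$ of smallest rank, which is also called a guard.
\end{enumerate}
Children and inner tasks inherit the payload positions that they contain. Guards inherit none.
\end{construction}

The first child of a task starts where the task starts, and the last child ends where it ends. For an exit task, the last child contains $b+1$.

A \emph{link} $e=(u,v)$ is a pair of consecutive children, and we write $\en(e)=\en(v)$. Its \emph{gap} is the interval between $u$ and $v$. Its \emph{threshold} is $\max(\rk(u),\rk(v))$ in an odd layer and $\rho(V)^-$ in an even layer. The gap of a link of layer $2j+1$ has length at most $L_{j+1}$. Hence, Lemma~\ref{lem:few} applies to it with $\theta$ equal to the threshold.

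\begin{lemma}\label{lem:size}
Every task generates at most $F$ tasks, so the plan has at most $N$ tasks. If $Z$ is an exit task of a run with period $\pi$, then all tasks of $\sigma_Z$ lie in an interval of length $3JD\pi$.
\end{lemma}
\begin{proof}
Each layer adds $\lambda^{O(1)}$ positions to a payload. An insertion in step~2 settles one of the two new intervals and, for the other one, lowers the rank at one end. So there are at most $2F_0$ insertions between two cells. The guards of a gap have strictly increasing ranks. Thus a task generates $\lambda^{O(1)}F_0\le F$ tasks.

The zones used in $\sigma_Z$ have length at most $D\pi$, by Fact~\ref{fct:fw} and Lemma~\ref{lem:cuts}. By periodicity, the first guard of an infinite gap ends within $\pi$ of the end of that gap. So each layer extends the occupied interval by at most $(D+1)\pi$.
\end{proof}

\subsection{The Clock}
The tasks of $\sigma_Z$ can be translated by any multiple of $\pi$, together with all scenarios descending from them. We first place them in $(b,b+4JD\pi]$, where $b$ is the end of the run of $Z$. We then translate them by $\xi_Z\pi$, for a number $\xi_Z\in[1\dd M]$ chosen below. A scenario lasts from its start time until its top task ends, and all these times lie in $[0\dd n^2]$.

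We associate \emph{risky} times with every part $S$ of a certified task:
\begin{itemize}
\item in the gap of each link of a layer $2j+1$ with threshold $\theta$, provided that $S$ has scale at most $j$: all matches of $S$ if $\rk(S)\le\theta$, and otherwise its non-lasting matches if $S$ belongs to an exit task of rank at most $\theta$;
\item in each outer gap, provided that $S$ belongs to a periodic certificate with period $\pi$: its exact matches less than $D\pi$ from the end of the gap. There are at most $D$ of them.
\end{itemize}
For a task of layer $0$, the risky times are the ends of the other tasks of layer $0$ and all times in gaps of links with threshold $\top$. All scenarios are included in these definitions. The \emph{own time} of a part $(t,k)$ is $t$, and that of a task of layer $0$ is its end.

\begin{proposition}\label{prp:clock}
There are numbers $\xi_Z$ and a prime $p=(NK)^{O(1)}$ such that a risky time is congruent to the own time modulo $p$ only if they are the same time of the same scenario.
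\end{proposition}
\begin{proof}
Choose the $\xi_Z$ independently and uniformly. The risky times fall into at most $6N^2$ sets, one for each pair formed by a part or a layer-$0$ task and a gap or a layer-$0$ task. Each set consists of at most $DB$ points and, for parts of exit tasks, at most $B$ progressions as in Lemma~\ref{lem:few}\eqref{it:b}.

Consider a pair from different scenarios. One of the two, say $\sigma_Z$ with period $\pi_Z$, is not an ancestor of the other. If all other numbers are fixed, then the relative position of the pair is $\pm\xi_Z\pi_Z$ plus a constant. The own time hits one of the points with probability at most $DB/M=B/G$. Now consider a progression with difference $\pi$.
\begin{itemize}
\item If the gap belongs to $\sigma_Z$, then the progression lies in a run shorter than $2\pi_Z$. It is hit for at most two values of $\xi_Z$.
\item If the part belongs to $\sigma_Z$, then its run has length at least $G\pi$, so $G\pi<2\pi_Z$. The progression spans at most $2M\pi$, so it is hit for at most $1+4M/G$ values.
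\end{itemize}
Hence the own time is risky with probability at most $6B/G$. Since $36N^2B/G<1$, some choice avoids all coincidences between different scenarios.

There remain $O(N^2BM)$ non-zero differences, each of absolute value $n^{O(1)}$. The product of the primes up to $x$ is $2^{\Omega(x)}$, so some prime $p=O(N^2BM\lambda)$ divides none of them.
\end{proof}

Every task shares its scenario and its end with a task of layer $0$. Consequently, the tasks of one layer, taken over all scenarios, have distinct ends modulo $p$.

\subsection{The Layers}
The automaton stores the current time modulo $p$ and one register for each layer $\ell\in[1\dd2J+1]$. After each letter, the layers are processed from the bottom up. A task $Z$ can \emph{fire} only at times congruent to $\en(Z)$. So one bit suffices to pass a fire upwards, and the clock tells which task has fired. A task of layer $0$ fires whenever the clock agrees with its end and the current letter is its letter.

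Every link $e=(u,v)$ has a prime $r_e$, chosen in Section~\ref{sec:primes}, and a \emph{label}. The label consists of the index of $u$ among the children, the number of closers up to and including $u$, and the \emph{class} of the parent. The class of a task is its rank together with, for a certified task, its number of parts and its type (plain; exit; entry or inner).

\begin{construction}\label{con:layer}
A register is either \emph{idle}, with threshold $\top$, or \emph{loaded} with the threshold, label, and prime of a link, a validity bit, and counters. A fire of a task $v$ of the layer below is \emph{heard} if $\rk(v)$ is at most the current threshold. In that case:
\begin{enumerate}
\item If $v$ is a first child, the fire is \emph{accepted}. If there is a link $e=(u,v)$, it is accepted if and only if the register is valid, holds the label and the prime of $e$, and $r_e$ divides all discrepancies defined below. No other fire is accepted.
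\item If $v$ is a last child and the fire is accepted, then the parent of $v$ fires.
\item If there is a link $(v,v')$, it is loaded, and it is valid if and only if the fire was accepted. Otherwise, the register becomes idle.
\end{enumerate}
The first \emph{discrepancy} is the time elapsed since loading minus $\en(v)-\en(u)$. In odd layers there are no others.

In an even layer, a loaded register also observes \emph{beats}. These are the fires of entry and inner tasks of rank $\rho$, where $\rho^-$ is the threshold; note that beats are not heard. The \emph{true beats} of $e=(u,v)$ are the fires of this kind that occur in the scenario of $e$ strictly between $\en(u)$ and $\en(v)$. If a task $w$ is the entry task or a true beat of some link, and another true beat of that link follows, let $\nxt(w)$ be the time until the next one. We take any such instance, or $0$ if there is none. The second discrepancy is the number of observed beats minus the number of true beats of $e$. Each observed beat gives one more discrepancy: the time since the previous beat (or since loading) minus $\nxt(w)$, where $w$ is the task that fired then.
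\end{construction}

Three counters modulo the stored prime suffice for these tests. They hold the elapsed time, the number of beats, and a countdown that is set to $\nxt(w)$ and clears the validity bit if it is non-zero at the next beat.

In a scenario, we run its layers on its text from its start time, with idle registers and a correctly set clock. A fire is \emph{true} if it occurs in the scenario of the task at the end of the task. All other fires are \emph{false}. We use the following consequences of the definition throughout.

\begin{observation}\label{obs:basic}
\begin{enumerate}
\item\label{it:indep} The fires heard by a layer, and their discrepancies, depend only on the lower layers. They do not depend on the primes of the layer itself.
\item\label{it:renew} When layer $\ell$ fires, so do all lower layers, and registers $1,\ldots,\ell$ become idle. Their subsequent behavior depends only on the clock and on the subsequent letters.
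\item A fire of a layer $\ell\ge1$ has a \emph{trace}: a sequence of consecutive heard fires, all accepted, that begins with a first child and ends with a last child. The trace contains no other first or last child, and it lies after the previous fire of the layer.
\end{enumerate}
\end{observation}

\subsection{The Primes}\label{sec:primes}
Suppose that a loaded register hears $v$ at time $i$, and let $e=(u,v)$ be a link. This step is \emph{faithful} if all discrepancies are zero. If it is not, and $r_e$ divides the first non-zero discrepancy, then $e$ \emph{collides} at time $i$.

For a payload position $t$ of a task $Z$, let $\Lambda(Z,t)$ consist of the links of $Z$ and of $\Lambda(Z',t)$, where $Z'$ is the child or inner task containing $t$. In layer $0$ this set is empty. For a certified task $Z$, let $\Lambda(Z)$ be the union of the sets $\Lambda(Z,t)$ over the probes $t$ of its parts. Then $|\Lambda(Z)|\le F^2$.

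The \emph{test run} of an exit task $Z$ is the execution of its layer on $\sigma_Z$, starting with the first link of $Z$ loaded. Its \emph{deviation}, if there is one, is the first heard fire that occurs before the last child of $Z$ has been heard and is not the next child of $Z$ firing at its end.

\begin{proposition}\label{prp:primes}
The primes $r_e=F^{O(1)}$ can be chosen so that the following holds.
\begin{enumerate}
\item\label{p:y} On the word $Y$, no link $e\in\Lambda(\mathrm{root},i^*)$ collides at time $\en(e)$.
\item\label{p:exit} Let $Z$ be an exit task with run $(a,b]$ and last child $v$. In $\sigma_Z$, no link $e\in\Lambda(v,b+1)$ collides at time $\en(e)$. Moreover, the deviation of the test run is not accepted unless it is a first child.
\item\label{p:trace} In every scenario, every trace has fewer than $m$ unfaithful steps.
\item\label{p:probe} For every certified task $Z$, scenario, and shift $s$, fewer than $m$ links $e\in\Lambda(Z)$ collide at time $\en(e)+s$.
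\end{enumerate}
\end{proposition}
\begin{proof}
We choose the primes layer by layer, from the bottom up, among the first $F^3$ primes. By Observation~\ref{obs:basic}\eqref{it:indep}, the discrepancies of a layer are known before its primes are chosen. A non-zero discrepancy has absolute value at most $n^2$, so it has at most $2\lambda$ prime divisors.

Suppose that a deviation is a fire of the second task of a link $e'$, while the link $e$ of $Z$ is loaded. If its first discrepancy were zero, then the first tasks of $e$ and $e'$ would have congruent ends. Then $e=e'$, and the fire would not be a deviation. So it suffices that $r_e$ does not divide this discrepancy. In total, \eqref{p:y} and \eqref{p:exit} forbid the divisors of at most $2J+2$ integers for each link. We choose the primes of a layer independently and uniformly among the remaining ones.

Conditioned on the primes of the lower layers and the other primes of the same layer, a given link collides at a given time of a given scenario with probability at most $1/(2F^2)$. For~\eqref{p:trace}, fix a scenario, a layer, and the time of the last fire. The only possible trace is determined by the lower layers. If it is accepted, its links have distinct indices, and every unfaithful step is a collision. So it violates~\eqref{p:trace} with probability at most $2^{-m}$. A fixed instance of~\eqref{p:probe} fails with probability at most $(F^2)^m(2F^2)^{-m}=2^{-m}$. There are $O(N^2n^2)$ events and $2^{-m}\le n^{-10}$, so the union bound completes the proof.
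\end{proof}

\section{Correctness of the Automaton}\label{sec:cor}
We say that layer $\ell$ is \emph{correct} if two conditions hold.
\begin{itemize}
\item During each task of layer $\ell$, in its scenario, the layer hears exactly the true fires of the children and accepts all of them. In particular, the task fires at its end, and the layer has no other fire during the task.
\item If $\ell$ is even, then $\nxt(w)$ does not depend on the instance chosen in its definition.
\end{itemize}
Layer $0$ is trivially correct. In the next three lemmas, we assume that layers $0,\ldots,\ell$ are correct.

Suppose that $v$ fires at time $\en(v)+s$ and that this is a faithful step of a link $(u,v)$. Then the previous heard fire occurred at time $\en(u)+s$, so by the clock it was a fire of $u$. In a correct even layer, the function $\nxt$ then determines the observed beats one by one. They are the true beats shifted by $s$, and they include the fires of all inner tasks between $u$ and $v$.

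\begin{lemma}\label{lem:payload}
Let $t$ be a payload position of a task $Z$ of layer $\ell$. Suppose that, in a scenario or on $Y$, the task fires at time $\en(Z)+s$, and the letter at $t+s$ differs from the letter at $t$ in the text of $Z$. Then some $e\in\Lambda(Z,t)$ collides at time $\en(e)+s$.
\end{lemma}
\begin{proof}
For $\ell=0$, the assumption cannot hold. Otherwise, follow the trace backwards. The first unfaithful step encountered is a collision of a link $e$ of $Z$ at time $\en(e)+s$. If there is none, then the child or inner task containing $t$ fired with shift $s$, and we use induction.
\end{proof}

\begin{lemma}\label{lem:sound}
Suppose that a certified task of layer $\ell$ has a false fire at time $i$ of a scenario $\sigma$. Then there are a task $Z$ of the same layer and class and a multiple $s$ of $p$ such that:
\begin{enumerate}
\item one part of $Z$, or $q^*$ consecutive parts if the certificate is strong, match with shift $s$;
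\item these matches lie between the previous fire of the layer (or the start time) and $i$;
\item the closers of these parts occur in the trace with shift $s$, and none of them is a first child;
\item $s\ne0$, or $Z$ does not belong to $\sigma$.
\end{enumerate}
In particular, none of these matches is risky.
\end{lemma}
\begin{proof}
The labels force all fires of the trace to be children of tasks of one class, and exactly $q$ of them to be closers, where $q$ is the number of parts. By Proposition~\ref{prp:primes}\eqref{p:trace}, the unfaithful steps split the trace into at most $m$ segments. One segment has at least $q/m$ closers. It consists of consecutive children of a single task $Z$, all firing with the same shift $s$.

Discard the first of these closers. Parts are separated by cuts, so the at least $q/m-1$ remaining parts lie after it, and the cells containing their probes belong to the segment. Distinct parts meet distinct cells. By Lemma~\ref{lem:payload} and Proposition~\ref{prp:primes}\eqref{p:probe}, fewer than $m$ of these parts fail to match. Hence at least $q/m^2-1$ consecutive parts match. This number is $1$ for $q=\qw$ and $q^*$ for $q=\qs$.

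If $s=0$ and $Z$ belongs to $\sigma$, then, by correctness, the trace ends with the true fire of $Z$, contrary to the assumption. The final statement follows from Proposition~\ref{prp:clock}.
\end{proof}

From any task of rank other than $\top$, following last children leads to a certified task of the same rank. That task fires whenever the original one does, and its certificate is strong if the original task is a strong zone. We apply Lemma~\ref{lem:sound} to all such tasks in this way.

\begin{lemma}\label{lem:exit}
In Lemma~\ref{lem:sound}, suppose that $Z$ is an exit task of a run $V=(a,b]$ with period $\pi$, and that one of the matches, at time $t'$, is exact. Then the period $\pi$ of the matched window does not continue until time $\min(i,t'+2M\pi)$.
\end{lemma}
\begin{proof}
We first show that the test run of $Z$ has a deviation. By Observation~\ref{obs:basic}\eqref{it:renew}, until time $b$ it hears the same fires as in the scenario of $Z$, and these include all closers. It cannot hear the last child at its end: the letter of $V^\infty$ at $b+1$ is wrong, so this would contradict Lemma~\ref{lem:payload} and Proposition~\ref{prp:primes}\eqref{p:exit}.

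Suppose that no deviation has occurred when the top task of $\sigma_Z$ fires. The current threshold is then at least $\rk(v)$, for a child $v$ of $Z$ that has fired in $\sigma_Z$. If $v$ is a letter, then the threshold is $\top$. Otherwise $v$ is strong, and Lemmas~\ref{lem:sound} and~\ref{lem:guard}, the latter applied to a sufficiently long interval, show that $V^\infty$ has a zone of rank at most $\rk(v)$. The top task has the smallest rank, so it is heard in both cases. Hence the deviation exists, and it occurs after time $b$ and no later than $b+(4JD+M)\pi$.

Now suppose that the period continues until $\min(i,t'+2M\pi)$. From the closer of the matched part until that time, the layer hears the fires of the test run shifted by $s$, again by Observation~\ref{obs:basic}\eqref{it:renew}. Since $t'-s\ge b-D\pi$, the shifted deviation occurs no later than $t'+2M\pi$. It also occurs no later than $i$, because no last child is heard before it. So the deviation belongs to the trace and is not its first element. This contradicts Proposition~\ref{prp:primes}\eqref{p:exit}.
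\end{proof}

\begin{proposition}\label{prp:correct}
All layers are correct.
\end{proposition}
\begin{proof}
Let $\ell\ge1$, let $j=\lfloor\ell/2\rfloor$, and assume that the lower layers are correct. We go through the tasks of layer $\ell$ in a scenario from left to right.

\subparagraph*{The first child is heard.}
The register is idle at the beginning of the outer gap preceding the task, or at the start time. Consider the part $I$ of the gap that remains after some of its guards (possibly none) have been heard. Suppose that a fire heard in $I$, before the next guard, sets a threshold $\theta<\top$. It is a false fire, either of a strong zone of rank at most $\theta$, or of an entry task of a run $V$ with $\rho(V)^-=\theta$. By Lemma~\ref{lem:sound}, $q^*$ consecutive parts match in $I$, and none of the matches is risky. By Lemma~\ref{lem:guard}, $I$ contains a $j$-zone of rank at most $\theta$. (If $I$ is infinite, we apply the lemma to a sufficiently long final part of it.)

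So there is a next guard, and its rank is at most $\theta$. By induction, every guard is heard, and after the last one the threshold stays equal to $\top$ until the end of the gap. Layer $\ell-1$ has no other fire during the first child, so that child is heard.

\subparagraph*{Nothing is heard in the gap of a link, for odd $\ell$.}
Let $I$ be the gap and $\theta$ the threshold, and suppose that a task of rank at most $\theta$ fires in $I$. This fire is false. If the task is a letter, then $\theta=\top$ and the time is risky, contradicting Proposition~\ref{prp:clock}. Otherwise, Lemma~\ref{lem:sound} gives a match that is not risky. It lies in $I$, because all lower layers fired at the left endpoint of $I$. By the definition of risky times, it must be a lasting match of a part of an exit task. This contradicts Lemma~\ref{lem:exit}.

\subparagraph*{Nothing is heard in the gap of a link, for even $\ell$.}
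Here the gap lies in a run $V$, and the threshold is $\rho(V)^-$. A fire of at most this rank, at a time $i$ in the gap, is false. Lemma~\ref{lem:sound} gives a match in the gap, and Lemma~\ref{lem:match} gives a site there. By Observation~\ref{obs:overlap}, this site has rank at least $\rho(V)$. That is possible only for an exact match of a part of rank $\rho(V)$ that belongs to an exit task. The matched window then has the period of $V$, which continues until time $i$. This contradicts Lemma~\ref{lem:exit}.

\subparagraph*{The function $\nxt$ is well defined.}
Let $w$ fire at time $i$ as the entry task or a true beat of a link in a run $V$, and let $V_w$ be the run of $w$. We claim that $V^\infty$ read from time $i$ equals $V_w^\infty$ read from time $\en(w)$. This is clear if the fire is true.

If it is false, Lemma~\ref{lem:sound} gives an entry or inner task $Z$ of rank $\rho(V)$ with a part that matches in $V$ with shift $s$. The match is exact by Observation~\ref{obs:overlap}. Since $Z$ lies entirely within its run, the two texts agree from the closer of this part until $\min(i,\en(Z)+s)$. By Observation~\ref{obs:basic}\eqref{it:renew} and the correctness of layer $\ell-1$, the trace follows the children of $Z$ to the last one. Hence $w=Z$ and $i=\en(Z)+s$, which proves the claim.

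Consequently, any two such fires of $w$ leave the lower registers idle, have the same clock value, and are followed by the same letters for as long as both runs last. True beats occur before the exit task starts, and thus inside the run. So if both fires are followed by another true beat, then the two delays are equal.

\medskip
We have shown that the layer hears exactly the children of the task and that all discrepancies are zero. Hence all children are accepted.
\end{proof}

\section{Proofs of Main Results}\label{sec:main}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Add one bit recording whether the top layer fired after the last letter, and accept if it did. By Proposition~\ref{prp:correct}, the root fires on $X$ at time $n$. If it fired on $Y$ at time $n$, then Lemma~\ref{lem:payload} with $s=0$ and $t=i^*$ would give a collision excluded by Proposition~\ref{prp:primes}\eqref{p:y}. So the automaton separates $X$ and $Y$.

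The plan is part of the transition function, and a state consists of the clock, the registers, and the extra bit. A register holds a threshold, a label, a prime, a bit, and three counters, so it has $F^{O(1)}$ values. The number of states is therefore
\[p\cdot F^{O(J)}=(NK)^{O(1)}=2^{O(J^2\log\lambda+\lambda/J)}=2^{O(\lambda^{2/3}(\log\lambda)^{1/3})}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:id}]
If two distinct words of length at most $n$ form an identity of $T_k$, then $k<\Sep(n)$. By Theorem~\ref{thm:main}, $\log^3k=O(\log^2n\cdot\log\log n)$, which gives the claimed bound on $n$.
\end{proof}

\end{document}
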